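\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{On the number of Auslander--Reiten components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that the Auslander--Reiten quiver of any Artin algebra $\Lambda$ of infinite representation type has infinitely many components. This proves two conjectures of Auslander, Reiten and Smal\o, known so far for algebras over perfect fields. Infinitely many components are met already by modules of bounded endolength, and for connected $\Lambda$ the number of components is exactly $|\Lambda|+\aleph_0$.\end{abstract}

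\maketitle

\section{Introduction}

Almost split sequences describe a module category locally: they determine the immediate neighbours of an indecomposable module. Auslander asked which modules admit such a description, and \v Saroch \cite{Sa} proved that the codomain of a right almost split map is always finitely presented. Hence, for an Artin algebra $\Lambda$, the Auslander--Reiten quiver $\Gamma_\Lambda$ records all almost split sequences, even if large modules are allowed. There remains the global question: can every indecomposable module of finite length be reached from finitely many of them by means of these sequences?

This is certainly so if $\Lambda$ is of finite representation type. Auslander, Reiten and Smal\o\ conjectured that it never happens otherwise \cite[Conjectures (2) and (3), p.~409]{ARS}: if $\Lambda$ is of infinite type, then $\Gamma_\Lambda$ should be disconnected, and it should even have infinitely many components. Our main result, Theorem~\ref{t:main}, proves both conjectures for all Artin algebras.

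For tame algebras over algebraically closed fields, the conjectures follow from \cite{CB} and the second Brauer--Thrall theorem \cite{Ba,Bo}. Over uncountable algebraically closed fields the latter theorem suffices, since components are countable. The closest earlier result is due to Chang and Tang \cite{CT}, who settled the case of algebras over perfect fields by twisting a one-parameter family of modules with field automorphisms.

The proof has two parts. The first one supplies infinitely many modules of the same length after an unramified extension of the ground ring (Theorem~\ref{t:family}). Over perfect fields this is \cite{Ba,Bo}. The published proofs cover neither imperfect fields nor rings of characteristic $p^n$, so we prove what we need in full. We follow the plan of Nazarova and Roiter \cite{NR,Ri} and reduce to subspace problems; see \cite{Bo2} for the history of this approach. Our local analysis of these problems is modelled on that of Roiter and Sergeichuk \cite{RS}. We then use coverings \cite{BG}, gradability of modules \cite{GG}, crowns and cleaving functors \cite{BGRS}, and the separation condition \cite{BL}.

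A family alone is not enough, since a single $\tau$-orbit may contain infinitely many modules of the same length \cite{LS}. In the second part, we descend to a ground ring with finitely generated residue field. There, components are told apart by the large primes dividing the dimensions of the division rings $\End(X)/\rad$. This is an arithmetic form of the twisting idea of \cite{CT}. The way back to $\Lambda$ may involve an inseparable extension, which destroys almost split sequences and can merge components. The key observation, Lemma~\ref{l:merge}, is that it never merges infinitely many of them.

After fixing the notation in \S2, we study subspace problems in \S3 and construct the families in \S4. The main theorem is proved in \S5, which uses nothing from \S\S3--4 except the statement of Theorem~\ref{t:family}.

\section{Preliminaries}

Modules are right modules of finite length, and $|X|$ denotes the length of a module $X$. Its \emph{endolength} is its length over $\End(X)$. Modules are counted up to isomorphism. We write $\tau$ for the Auslander--Reiten translation, and we say \emph{sink map} and \emph{source map} for minimal right and left almost split maps. An indecomposable module is \emph{stable} if its $\tau$-orbit contains no projective and no injective module. A component of $\Gamma_\Lambda$ is \emph{regular} if it consists of stable modules; all but finitely many components are regular.

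For the basic theory, including the Harada--Sai lemma, we refer to \cite{ARS}. If $X$ and $Y$ lie in different components, then $\Hom(X,Y)=\rad^n(X,Y)$ for all $n$. Units lift along surjections of Artin algebras, and two generators of a cyclic module differ by a unit. We shall also use the following.

\begin{thm}\label{t:known}
\begin{enumerate}
\item {\rm(\cite{IT})} The composite of irreducible maps along a sectional path of length $n$ does not lie in $\rad^{n+1}$.
\item {\rm(\cite{AS})} Let $\MM$ be a functorially finite subcategory of modules closed under extensions and direct summands. Then $\MM$ has sink and source maps, and each indecomposable object which is not Ext-projective is the end of an almost split sequence in $\MM$.
\end{enumerate}
\end{thm}

By a \emph{Cohen ring}, we mean a field or a commutative local artinian ring whose maximal ideal is generated by a prime number $p$. By Cohen's structure theorem, a connected Artin algebra is a finite algebra over a Cohen ring $R$. We denote the strict henselization of $R$ by $R^s$. It is a Cohen ring with separably closed residue field, and it is the union of finite \'etale local extensions $R'$ of $R$. Every $\Lambda\otimes R^s$-module is defined over some $R'$. Every $\Lambda\otimes R'$-module $Y$ is a direct summand of $Y\otimes_RR'$.

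An inclusion $R_0\subseteq R$ of Cohen rings is faithfully flat, so $-\otimes_{R_0}R$ commutes with $\Hom$ and $\Ext$. It takes nilpotent ideals to nilpotent ideals, hence radical maps to radical maps. In particular, non-isomorphic indecomposable modules acquire no common direct summand, and infinite representation type is preserved.

\begin{lem}\label{l:cohen} Each finite subset of a Cohen ring $R$ lies in a Cohen subring with finitely generated residue field.\end{lem}

\begin{proof} This is clear for fields. Let $R$ have characteristic $p^n$, and lift a $p$-basis of the residue field to $B\subseteq R$. The ring $R$ is generated by $B$ and the $p^n$-th powers. So the given elements are polynomials in a finite set $B_0\subseteq B$ and finitely many $x_i^{p^n}$. Let $k_0$ be the field generated by the residues of $B_0$ and the $x_i$.

The residues of $B_0$ extend to a $p$-basis of $k_0$, which is a separating transcendence basis over $\mathbb F_p$. Lift it to a set containing $B_0$, localize the generated subring at $p$, and adjoin a Hensel lift of a primitive element of $k_0$. We get a Cohen ring with residue field $k_0$. It contains each $x_i^{p^n}$, since this power depends only on the residue of $x_i$.
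\end{proof}

\section{Subspace problems}

In this section and the next, $k$ is a separably closed field. Finite-dimensional division algebras over $k$ are purely inseparable fields. The tensor product of two of them is local, and there is at most one $k$-homomorphism between them. We fix such a field $D$ and put $\delta=[D:k]$. Unless indicated, dimensions are taken over $k$.

A \emph{problem} is a $k$-linear Krull--Schmidt category $K$ with finitely many indecomposables, together with a faithful $k$-linear functor $M=\bigoplus_vM_v$ to finite-dimensional $D$-spaces graded by a finite set of \emph{vertices}. If a functor is not faithful, we tacitly factor out its annihilator. We reserve the word \emph{object} for chosen representatives of the indecomposables.

A \emph{representation} is a pair $(X,Q)$, with $X\in K$, equipped with a graded $D$-linear map $M(X)\to Q$. Up to summands with $X=0$, it is determined by $X$ and the kernel $U\subseteq M(X)$. A problem is \emph{finite} if it has finitely many indecomposable representations, and \emph{discrete} if it has finitely many representations in each dimension.

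Discreteness survives deleting objects or vertices, enlarging the morphism spaces, and $D$-duality. It also survives replacing $M$ by the factors of a filtration by subfunctors, placed at different vertices. Indeed, every family of subspaces of the factors is induced by a subspace of $M(X)$.

In a discrete problem, $\Aut(X)\times\Aut(Q)$ has finitely many orbits on the space of graded maps $M(X)\to Q$, and scalars act trivially. Since $k$ is infinite, the \emph{Tits form}
$$\chi(X,Q)=\dim\End(X)+\dim\End(Q)-\dim\Hom(M(X),Q)$$
is positive for $(X,Q)\ne0$. In particular, for $X\neq0$ and $d_v=\dim_DM_v(X)$,
\begin{equation}\label{e:tits}\dim\End(X)>\delta\sum_v\lfloor d_v^2/4\rfloor.\end{equation}

For the rest of this section, $K$ is a discrete problem with one vertex.

\begin{lem}\label{l:local} Let $x$ be an object and $E=\End(x)$. The radical series of the $E$-module $M(x)$ has $n\le3$ layers, each of them a simple $E\otimes D$-module. If $n=1$, then $E$ is a field.

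If $n\geq2$, there is a $D$-basis $x_1,\dots,x_n$ of $M(x)$ in which $E$ consists of triangular matrices with constant diagonal, all diagonals $d\in D$ occur, and $DS\subseteq E$ for the shift $S:x_i\mapsto x_{i+1}$. Either $\rad E$ consists of all strictly triangular matrices, or $n=3$ and $\rad E=DS+DS^2$.
\end{lem}

\begin{proof} Let $\bar E=E/\rad E$, let $F$ be the residue field of $\bar E\otimes D$, and let $l_i$ be the lengths of the layers over $\bar E\otimes D$. Placing the layers at different vertices and applying \eqref{e:tits} to $x\oplus x$, we get $[F:\bar E][F:D]\sum_il_i^2<4$. This proves the first claim. If $n=1$, then $\rad E=0$ by faithfulness. If $n\ge2$, then $\bar E=F=D$.

In the latter case, $(\rad E)^{n-1}$ consists of all matrices with the single entry $x_1\mapsto Dx_n$. If $n=3$, then $\rad E$ modulo these matrices is a $D$-subspace of $D^2$ on which neither coordinate vanishes. The rest follows by scaling the basis.
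\end{proof}

We call $x$ \emph{small} if $n=1$ and \emph{big} otherwise. It is a \emph{triple} if $n=3$. The layers are the \emph{points} of $x$. We denote them by $x_1,\dots,x_n$ too, and we fix the corresponding decomposition $M(x)=\bigoplus_pM_p$.

For points $p$ of $x$ and $q$ of $y$, write $p\ge q$ if $K(x,y)$, applied to the term of the radical series with top $p$, generates a space containing $M_q$. As the radical of $K$ is nilpotent, this is a partial order on the set $\PP$ of all points. A morphism has non-zero entries only at positions $(p,q)$ with $p\geq q$. We write $p\parallel q$ if $p$ and $q$ are incomparable. We write $p\gg q$ if $p>q$ and $K$ contains all maps whose only non-zero entry is at $(p,q)$.

For objects $x,y$, a position $(x_i,y_j)$ with $x_i>y_j$ is a \emph{step} if there is no other such position $(x_{i'},y_{j'})$ with $i'\geq i$ and $j'\le j$. Distinct steps lie in distinct rows and distinct columns.

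\begin{defn} We call $K$ \emph{saturated} if the following hold.
\begin{enumerate}
\item[(S1)] If $p>q$ and exactly one of the two points belongs to a big object, then $p\gg q$.
\item[(S2)] For big $x,y$, the space $\rad(x,y)$ consists of all matrices with entries at positions $p>q$, subject to at most one $D$-linear equation. This equation involves two or three entries, all at steps.
\end{enumerate}
The set of positions occurring in such an equation is a \emph{tie}. A saturated problem is \emph{standard} if $D\cdot\mathrm{id}\subseteq\End(x)$ for all big $x$.
\end{defn}

An \emph{unfolding} $\UU$ of a standard problem has finitely many vertices and objects. Each object $\xi$ is a copy of an object of $K$, and each of its points is placed at some vertex. We require:
\begin{enumerate}
\item[(U1)] two copies of the same point are never placed at the same vertex;
\item[(U2)] given $\xi,\zeta$ and a tie between the underlying objects, if the two points of one of its positions are placed at a common vertex, then so are those of each of its positions.
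\end{enumerate}
The morphisms of $\UU$ are the morphisms of $K$ which respect the resulting grading by vertices. Then $\UU$ is a problem, and forgetting the vertices defines a push-down functor $\pi$ to representations of $K$. By (U1) and (U2), the part of a morphism of $K$ which respects the vertices is again a morphism.

\begin{lem}\label{l:cleave} Every unfolding of a discrete standard problem is discrete.\end{lem}

\begin{proof} By the last remark, $\Hom_\UU(-,Y)$ is a direct summand of the functor $\Hom_K(\pi-,\pi Y)$. Suppose that $\pi Y\cong W$ for infinitely many $Y$. Then $\Hom_K(\pi-,W)$ has infinitely many non-isomorphic representable summands with local endomorphism rings. The direct sum of any finitely many of them is a summand too. Evaluating at the sum of all the representations $(\xi,M(\xi))$ and $(0,D_v)$, we get a contradiction.
\end{proof}

A \emph{line} is a sequence of points $b_0,a_1,b_1,\dots,a_n,b_n,a_{n+1}$, with $n\geq0$, such that $a_i,b_i$ are distinct points of one object and $b_i\parallel a_{i+1}$. A \emph{crown} is a cyclic sequence $a_1,b_1,\dots,a_n,b_n$ with the same properties.

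\begin{lem}\label{l:crown} There is no crown, and no line whose two ends belong to triples. In particular, any two points of triples are comparable.\end{lem}

\begin{proof} Add to $K$ all matrices with entries at positions $p>q$. We obtain a discrete standard problem with the same order and no ties. Unfold it by taking a separate copy of each object in the sequence. Place $b_i$ and $a_{i+1}$ at a common vertex, and every other point at a vertex of its own. There are no non-zero radical morphisms.

For a crown, the sum of all objects makes both sides of \eqref{e:tits} equal to $n\delta$. For a line, the sum of two copies of each object makes both sides equal to $4(n+2)\delta$.
\end{proof}

\begin{lem}\label{l:sat} The problem $K$ is saturated.\end{lem}

\begin{proof} (S1). Let $x$ be big and $y$ small, and let $F$ be the field generated by $\End(y)$ and $D$. Then $\Hom_D(M(y),M(x))\cong F[t]/(t^n)$, with $t$ acting as the shift. The subgroup $K(y,x)$ is stable under $\End(y)$ and $Dt$. So if it contains an element of order $j$ in $t$, it contains $(t^{j+1})$. As all diagonals occur in $\End(x)$, it then contains $(t^j)$. The argument for $K(x,y)$ is dual.

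\smallskip
(S2). By Lemma~\ref{l:local}, we may take $x\neq y$, with $a$ and $b$ points. Using the two shifts, identify $\Hom_D(M(x),M(y))$ with $D[s,t]/(s^a,t^b)$, where $s^it^j$ is the matrix unit $x_{a-i}\mapsto y_{1+j}$. Put $\mathfrak m=(s,t)$ and $H=K(x,y)$. The positions $p>q$ span a monomial ideal $\mathfrak b$ whose minimal generators are the steps. We have $\mathfrak mH\subseteq H$. The image $\bar H$ of $H$ in $\mathfrak b/\mathfrak{mb}$ is a $D$-subspace on which no coordinate vanishes.

We must show that $\bar H$ has codimension at most one and that $\mathfrak{mb}\subseteq H$. By Nakayama's lemma, the inclusion follows once $\mathfrak{mb}$ vanishes modulo $\mathfrak mH+\mathfrak m^2\mathfrak b$. This is clear if $\bar H$ has codimension zero.

Suppose there are three steps, necessarily $s^2,st,t^2$, that is, the positions $(x_i,y_i)$. On the objects $x,y$, the spans of $\{x_i,y_i\mid i\geq j\}$ form a filtration by subfunctors. If $\dim_D\bar H=1$, its factors violate \eqref{e:tits} for $x\oplus y$, both sides being $3\delta$. Let $\bar H$ be a plane. If $s\bar H$ and $t\bar H$ were both one-dimensional, then $\bar H=\langle s^2,t^2\rangle$, which is excluded. So one of them spans both cubic monomials, as required.

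Suppose there are two steps $m=s^it^j$ and $m'=s^{i'}t^{j'}$, with $i>i'$ and $j<j'$, and $\bar H=D(m+\lambda m')$. Then $sm\equiv-\lambda sm'$ and $tm\equiv-\lambda tm'$. If $sm\ne0$, then $(i,i')=(1,0)$ and $sm'$ is a multiple of $tm$. Symmetrically, if $tm'\neq0$, then $(j,j')=(0,1)$ and $tm$ is a multiple of $sm'$. So all four products are congruent to zero unless $a=b=3$, $m=s$ and $m'=t$.

In this last case, $x_2>y_1$, $x_3>y_2$ and $x_3\not>y_1$. By Lemma~\ref{l:crown}, $y_1>x_3$, and $(y_1,x_3)$ is the only position of $K(y,x)$. Some composite $x\to y\to x$ has a non-zero entry at $(x_2,x_3)$ and zero at $(x_1,x_2)$. So $\End(x)$ contains all strictly triangular matrices. Composing $H$ with the matrices $x_1\mapsto Dx_2$, we find in $H$ a $D$-line congruent to $Ds^2$ modulo $\mathfrak m^3$. Together with $\mathfrak mH$, it spans an ideal, which equals $\mathfrak m^2=\mathfrak{mb}$.
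\end{proof}

Over an imperfect field, $K$ need not be standard. This turns out to be harmless.

\begin{lem}\label{l:untwist} Replace $\End(x)$ by $D\cdot\mathrm{id}+\rad\End(x)$ for every big object $x$. The resulting standard problem is discrete, and it is finite only if $K$ is.\end{lem}

\begin{proof} We change one object $x$ at a time and call the new problem $K^0$. Only a triple with $\rad\End(x)=DS+DS^2$ needs attention. Its endomorphisms with diagonal $d$ are given by an equation $f_{12}-f_{23}=\partial(d)$ with $\partial:D\to D$ additive. In $K^0$, the right-hand side is zero. Assume first that
$$\text{every point $q\ne x_2$ satisfies $x_1\gg q$ or $q\gg x_3$.}\eqno{(\dagger)}$$
The sum $L$ of all $M_q$ with $x_1\gg q$ is a subfunctor of $M$. It contains all $M_q$ with $q<x_2$. Given $U\subseteq M(X)$, where $x$ occurs $n$ times in $X$, let $x_i:D^n\to M(X)$ be the three embeddings and put
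$$T=\{t\in D^n\mid x_2(t)\in U+L(X)\}.$$
The diagonal part of any morphism of representations, over $K$ or over $K^0$, preserves $T$. Call $U$ \emph{adapted} if $T$ is a coordinate subspace. In both problems, every representation is isomorphic to an adapted one, and direct sums of adapted representations are adapted. So it suffices to show that adapted $U,U'$ are isomorphic over $K$ if and only if they are so over $K^0$.

Let $f$ be an isomorphism over $K$, with diagonal part $g\in\mathrm{GL}_n(D)$ at $x$. Applying $\partial$ entrywise, we get $\partial(g)T\subseteq T'$. Write $\partial(g)=g'+g''$, where $g'$ has image in $T'$ and $g''T=0$.

Choose a linear map $u:T'\to U'$ with $u(t)\in x_2(t)+L(X')$. Let $f'$ send $x_1(t)$ to $u(g't)$ and kill the other coordinates. Further, choose $\ell:M(X)\to D^n$ which kills $U+L(X)$ and satisfies $\ell x_2=g''$, and put $f''=x_3\ell$. By $(\dagger)$, the map $f-f'+f''$ is a morphism of $K^0$. It is invertible and sends $U$ into $U'$. The converse is the same with the signs changed.

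\smallskip
It remains to prove $(\dagger)$. Let a point $q$ of $y$ violate it. By saturation, $q\parallel x_2$, so $y$ is not a triple. We keep only the objects $x,y$. If $y$ is small, there are no morphisms between them by (S1). Then $x^a\oplus y$ with $a=\dim_DM(y)$ violates \eqref{e:tits}.

So $y$ has two points, and by duality we may assume $q=y_1$. The position $(y_1,x_3)$ cannot belong to a tie. Hence $q\parallel x_3$ and $K(y,x)=0$. If $q\parallel x_1$, factor out $M_{y_2}$ to return to the previous case.

Otherwise $q<x_1$, and we enlarge $K(x,y)$ by dropping its equation, if there is one. Now $(\dagger)$ holds, so we may pass to $K^0$. Unfold it as follows. Place the points of one copy of $x$ at the vertices $1,2,3$, those of another copy at $0,1,2$, and those of $y$ at $2,4$. The only radical morphisms form a $D$-line between the two copies of $x$. For the sum of two copies of each object, both sides of \eqref{e:tits} equal $16\delta$, a contradiction.
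\end{proof}

\begin{prop}\label{p:height} If $K$ is standard, there is a strictly increasing function $h:\PP\to\mathbb Z$ such that $h(p)-h(q)$ is constant on each tie.\end{prop}

\begin{proof} We start with a factorization property.
\begin{enumerate}
\item[$(*)$] If $(p,q)$ belongs to a tie $\sigma$ and $p>r>q$, then there are another $(p',q')\in\sigma$ and a point $r'$ such that $\{(p,r),(p',r')\}$ and $\{(r,q),(r',q')\}$ are ties.
\end{enumerate}
Indeed, take radical morphisms $f,g$ with entries at $(p,r)$ and $(r,q)$ whose product is non-zero. If the position is not in a tie, we choose the morphism with no other entry. If it is, we choose it with exactly one other entry, anywhere in that tie. For every such choice, $gf$ must have a second non-zero entry in $\sigma$. This gives $(*)$.

Call the covering pairs $p>q$ \emph{edges}, with \emph{top} $p$ and \emph{bottom} $q$. Call a tie \emph{short} if it consists of edges. By $(*)$ and induction, the condition on $h$ imposed by a two-element tie follows from those imposed by short ties. The same holds for a three-element tie containing no edge. The only other ties which are not short have the form $\{(p_0,q_0),(p,q),(p',q')\}$ with exactly one edge, $(p_0,q_0)$.

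For such a tie, $(*)$ shows that $r\mapsto r'$ is an isomorphism between the intervals $[q,p]$ and $[q',p']$. If $r\parallel s$ in the first one, then $r,r',s',s$ is a crown. So the intervals are chains $p=r_0>\dots>r_m=q$ and $r'_0>\dots>r_m'$. Subdivide the edge $(p_0,q_0)$ into a chain $p_0=r_0''>\dots>r_m''=q_0$. Assign each new point $r_i''$ to the object of $r_i$, and add $(r''_{i-1},r_i'')$ to the short tie $\{(r_{i-1},r_i),(r'_{i-1},r'_i)\}$.

Doing this for all such ties, we get a poset $\PP^+$. Its edges are partitioned into \emph{classes}: the short ties, possibly enlarged, and singletons. Within a class, the tops belong to one object, and so do the bottoms. It suffices to find $h:\PP^+\to\mathbb Q$ whose difference along an edge is positive and depends only on the class.

Call a point \emph{heavy} if it lies in an interval of $\PP^+$ which is a chain whose ends are original points of triples. A point incomparable with it is then incomparable with one of these ends. Call an object heavy if all its points are heavy. Triples and objects which received new points are heavy.

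There is no crown in $\PP^+$, even if we allow $a_i=b_i$ for heavy objects. Indeed, without heavy objects it would be a crown in $\PP$. Otherwise, the stretch between two consecutive occurrences of heavy objects is a line with heavy ends. We can replace these ends, one after the other, by points of triples. Both cases contradict Lemma~\ref{l:crown}.

Suppose that $h$ does not exist. A subspace of $\mathbb Q^n$ with no strictly positive vector is orthogonal to a non-zero non-negative vector. So there is a non-zero circulation on the edges, oriented downwards, whose sum over each class is non-negative. As $\PP^+$ has no oriented cycle, some edge has negative flow. Every negative edge has a positive edge in its class.

Given a positive edge with top $t'$, the total flow into $\{r\mid r<t'\}$ is zero, so a negative edge enters this set too. Its top is equal to $t'$ or incomparable with $t'$. We thus obtain a cyclic sequence of negative edges $\varepsilon_i$ and positive edges $\varepsilon_i'$, with tops $t_i$ and $t_i'$, such that $\varepsilon_i,\varepsilon'_i$ are in one class, and $t_i'=t_{i+1}$ or $t_i'\parallel t_{i+1}$.

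Suppose that some segment $i,\dots,j$ satisfies $t'_l=t_{l+1}$ for $i\le l<j$, and $t_j'=t_i$. Distinct edges with a common top have incomparable bottoms, so the bottoms in this segment form a crown. If there is no such segment, cut the sequence at the incomparabilities. The first and last tops of the pieces then form a crown. Either way, we have a contradiction.
\end{proof}

\section{Construction of families}

Let $K$ be a discrete standard problem. A \emph{grading} of an unfolding $\UU$ assigns an integer $g(\xi,p)$ to each point $p$ of each object $\xi$ so that all morphism spaces of $\UU$ are homogeneous. It is \emph{trivial} if $g(\xi,p)=a(\xi)+b(v)$ for rational-valued functions $a,b$, where $v$ is the vertex of $p$.

The \emph{cover} defined by $g$ has objects $(\xi,n)$ for $n\in\mathbb Z$, with the point $p$ placed at $(v,n+g(\xi,p))$. Each finite part of the cover is again an unfolding.

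\begin{lem}\label{l:lift} Let $g$ be a grading of $\UU$ and $U\subseteq M(X)$ a representation. For some $m\neq0$, this representation lifts to the cover defined by $mg$.\end{lem}

\begin{proof} The grading gives an action of $\mathbb G_m$ on $M(X)$ which normalizes $\End(X)$. Consider the smooth group $G=\Aut(X)\rtimes\mathbb G_m$. By Lemma~\ref{l:cleave}, the stabilizer of $U$ in $G(k)$ has infinite image in $k^\times$. Its Zariski closure is a smooth group, and a maximal torus of it maps onto $\mathbb G_m$.

Over a separably closed field, tori are split and maximal tori are conjugate by rational points \cite[Appendix A.2]{CGP}. So $U$ is fixed by a cocharacter of degree $m\ne0$ over $\mathbb G_m$. After changing the decomposition $X=\bigoplus\xi_j$, this cocharacter lies in the maximal torus formed by $\mathbb G_m$ and the scalars on the $\xi_j$. Thus $U$ is homogeneous for degrees of the form $n_j+mg(\xi_j,p)$.
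\end{proof}

An unfolding is \emph{directed} if it has no cycle of non-zero radical morphisms between objects. Then the endomorphism rings of its objects are fields, and distinct points of an object lie at distinct vertices. We view $\chi$ as a quadratic form on the lattice with basis $e_i$ indexed by the objects and the vertices.

\begin{prop}\label{p:form} There is $\epsilon>0$ such that $\chi(w)\geq\epsilon\sum_iw_i^2$ for all directed unfoldings of $K$ and all vectors $w\geq0$.\end{prop}

\begin{proof} Put $(u,w)=\chi(u+w)-\chi(u)-\chi(w)$, and join $i\neq j$ if $(e_i,e_j)\neq0$. By (U1), the degrees in this graph and the coefficients of $\chi$ are bounded in terms of $K$. The number $(e_i,e_j)$ can be negative only for an object and a vertex. It is divisible by $\chi(e_i)$, so the reflections $s_i(w)=w-(w,e_i)e_i/\chi(e_i)$ preserve the lattice. A rational quadratic form attains its minimum on the standard simplex at a rational point. Hence $\chi(w)>0$ for all real $0\neq w\geq0$.

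\smallskip
\emph{Step 1.} Let $\chi$ be positive definite on the span of a set $J$ of indices. Let $w$ arise from some $e_j$, $j\in J$, by reflections $s_i$, $i\in J$, each of which increases the vector. The support of $w$ is connected. We claim that its size $n$ is at most a number $r$ depending only on $K$.

The $e_i$ in the support generate an irreducible root system of rank $n$ containing $w$. If $n>8$, it is of classical type. In the usual coordinates, each root has either one non-zero coordinate, or two equal to $\pm1$. The $n+1$ roots $e_i$ and $-w$ satisfy a linear relation with positive coefficients. They use at least $n$ coordinates, each at least twice. So the number of roots with a single coordinate, plus the total excess of the uses over two, is at most two.

Discard $-w$, the roots with a single coordinate, and the roots using a coordinate which is used more than twice. We have discarded at most seven roots. Two remaining roots sharing a coordinate have opposite signs there, and they form no cycle by linear independence. So they form disjoint paths whose ends attach to discarded roots. There are at most seven of these paths. We get an induced path with at least $(n-7)/7$ nodes, all of whose edges have $(e_i,e_j)<0$.

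This path alternates between objects and vertices. Two consecutive objects on it have no morphisms between them, so their points at the common vertex are incomparable. The path therefore yields a line. A line passing through more than $|\PP|$ objects repeats some $a_i$ and contains a crown. By Lemma~\ref{l:crown}, the claim follows.

\smallskip
\emph{Step 2.} Let $w\geq0$, and let $I$ be a set of indices at mutual distances greater than $2r+1$. Minimize $\chi(x)$ over real $x\geq0$ agreeing with $w$ on $I$, and take a minimizer of minimal support. Let $J$ be the part of its support outside $I$. Then $(x,e_j)=0$ for $j\in J$, and $\chi$ is positive semidefinite on $J$. It is even definite, since moving along an isotropic vector would shrink the support.

Given $j\in J$, apply increasing reflections to $e_j$ as long as possible. We reach $u\geq0$, supported in $J$, with $(u,e_i)\geq0$ for all $i\in J$. One of these inequalities is strict, while $(u,x)=0$. Hence the support of $u$ is adjacent to $I$. By Step 1, $j$ is at distance at most $r$ from $I$.

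So $x$ is an orthogonal sum of vectors supported in the balls of radius $r$ around the elements of $I$. Only finitely many forms occur on such balls. Therefore $\chi(w)\geq\chi(x)\geq\epsilon_0\sum_{i\in I}w_i^2$, where $\epsilon_0>0$ depends only on $K$. Finally, the indices can be partitioned into a bounded number of such sets $I$.
\end{proof}

\begin{prop}\label{p:knit} Let $\UU$ be a directed unfolding all of whose gradings are trivial. Then the endomorphism ring of each indecomposable representation is isomorphic to $D$ or to $\End(\xi)$ for an object $\xi$.\end{prop}

\begin{proof} Call a set $\LL$ of objects \emph{initial} if it is closed under predecessors, and let $\MM_\LL$ be the category of representations $(X,Q)$ with $X\in\operatorname{add}\LL$. These are the modules over a triangular matrix algebra whose restriction to $\LL$ is projective. This subcategory is closed under extensions and summands. It is functorially finite: use a projective cover of the restriction, or a left projective approximation and a pushout. So Theorem~\ref{t:known}(2) applies.

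The indecomposable Ext-projectives are the $(0,D_v)$ and the $P_\xi=(\xi,M(\xi))$. The sink map of $P_\xi$ starts in $R_\xi=(X',M(\xi))$, where $X'\to\xi$ is the sink map in $\UU$. Each non-zero summand of $R_\xi$ has non-zero second entry. By the \emph{parts} of $\LL$, we mean the connected components of the graph joining each object of $\LL$ to its vertices. Let $\xi$ be maximal in $\LL$, and put $\LL'=\LL\setminus\{\xi\}$.

\smallskip
\emph{Each grading of $\LL'$ has a non-zero multiple which extends to $\LL$.} If $\xi$ is small, any degree will do. If $\xi$ is big, apply Lemma~\ref{l:lift} to $R_\xi$. At each vertex, $M(\xi)$ has $D$-dimension at most one, so we can give degrees to the points of $\xi$ making $M(X')\to M(\xi)$ homogeneous. All morphisms from $\LL'$ to $\xi$ factor through this map, so we get a grading. By iteration, a multiple extends to $\UU$.

\smallskip
\emph{Non-isomorphic indecomposable summands of $R_\xi$ lie on different parts of $\LL'$.} If $\xi$ is small, then $M(\xi)$ is simple over $\End(R_\xi)\otimes D$, so all the summands are isomorphic. Let $\xi$ be big. An indecomposable summand occupies a subset of the points of $\xi$. Give these points degree one, and all other points of $\LL$ degree zero. This is a grading, and a multiple of it extends to a trivial grading of $\UU$. The corresponding function $b$ is constant on the parts of $\LL'$, and it separates the chosen points from the other points of $\xi$. The assertion follows.

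\smallskip
Call an indecomposable $Y$ \emph{preprojective} if the chains of irreducible maps between indecomposables ending in $Y$ have bounded length. Then each indecomposable with a non-zero radical map to $Y$ starts such a chain. In particular, it is preprojective, $Y$ lies on no cycle, and $\End(Y)$ is a field. We prove by induction on $|\LL|$ that all indecomposables of $\MM_\LL$ are preprojective.

Let $Z$ be an indecomposable summand of $R_\xi$, or a predecessor of one in $\MM_{\LL'}$. We check that its sink map in $\MM_{\LL'}$ is a sink map in $\MM_\LL$. This is clear for projective $Z$. Otherwise, let $\eta\in\Ext^1(Z,Z')$ be the almost split sequence in $\MM_{\LL'}$. The previous paragraph and the absence of cycles give $\Hom(R_\xi,Z')=0$. Any $Y=(X_0\oplus\xi^a,Q)$ in $\MM_\LL$ fits into an exact sequence
$$0\longrightarrow R_\xi^a\longrightarrow Y'\oplus P_\xi^a\longrightarrow Y\longrightarrow0,\qquad Y'=(X_0\oplus X'^a,Q)\in\MM_{\LL'}.$$
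If $f:Y\to Z$ is not a split epimorphism, then $f^*\eta$ vanishes on the middle term. So it comes from $\Hom(R_\xi^a,Z')=0$, as required.

It follows that $P_\xi$ is preprojective in $\MM_\LL$. This holds for every maximal $\xi$, and hence for all projectives. By the meshes, and induction on the maximal length of a chain, the preprojectives are closed under immediate successors. Each of them lies in the $\tau$-orbit of a projective, so it has the same endomorphism field.

Since $\chi(Y)\le\dim\End(Y)$, Proposition~\ref{p:form} bounds the dimensions of the preprojectives. Every indecomposable receives a non-zero map from a projective. Factoring it through source maps and using the Harada--Sai lemma, we see that every indecomposable is preprojective.
\end{proof}

\begin{cor}\label{c:subspace} Every discrete problem with one vertex is finite.\end{cor}

\begin{proof} By Lemmas~\ref{l:sat} and~\ref{l:untwist}, we may assume that the problem is standard. Let $Y=(X,Q)$ be indecomposable with $X\neq0$. The function $h$ from Proposition~\ref{p:height} is a grading, and its non-zero multiples define directed covers. By Lemma~\ref{l:lift}, $Y\cong\pi\tilde Y$ for a representation $\tilde Y$ of a directed unfolding $\UU$.

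We may assume that every object occurs in $\tilde Y$ and every vertex carries a point. The total number of objects and vertices is then at most $2\dim_DM(X)$; choose $\UU$ for which it is maximal. Given a grading $g$ of $\UU$, lift $\tilde Y$ by Lemma~\ref{l:lift}. By maximality, the support of the lift maps bijectively onto $\UU$. This says that $g$ is trivial.

By Proposition~\ref{p:knit}, $\chi(\tilde Y)\leq\dim\End(\tilde Y)$ is bounded independently of $Y$. By Proposition~\ref{p:form}, so is the dimension of $Y$. Discreteness finishes the proof.
\end{proof}

We can now return to modules.

\begin{thm}\label{t:family} Let $\Lambda$ be a finite algebra over a Cohen ring with separably closed residue field $k$. If $\Lambda$ is of infinite representation type, it has infinitely many modules of some length.\end{thm}

\begin{proof} Suppose not. We may assume that $\Lambda$ is basic and that its proper factor rings are of finite type. Let $I$ be a minimal ideal inside the radical. Then $I=eIf$ for primitive idempotents $e,f$, and $I$ is a bimodule over their residue fields $D_e,D_f$.

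Consider the representations $h=(W\otimes_{D_e}I\to V)$ of this bimodule. A module $Y$ gives one without simple summands, namely $h(Y)$ with $W=Y/\{y\mid yI=0\}$ and $V=YI$. Conversely, let $h$ have no simple summands, and put $n=\dim_{D_e}W$. Let $X_h$ be the quotient of $(e\Lambda)^n$ by the kernel of $I^n\to V$. Then $h(X_h)=h$, every map $h\to h(Y)$ is induced by a map $X_h\to Y$, and $X_h/X_hI$ is a projective $\Lambda/I$-module.

So the bimodule has finitely many representations in each dimension. Counting dimensions as for \eqref{e:tits}, we get $\dim_{D_e}I\cdot\dim_{D_f}I\le3$. By \cite{DR}, it has finitely many non-simple indecomposable representations $h_1,\dots,h_r$. Their endomorphism rings are division rings, and we can order them so that $\Hom(h_j,h_i)=0$ for $i<j$.

Let $\DD_j$ consist of the modules $Y$ with $h(Y)\in\operatorname{add}(h_1\oplus\dots\oplus h_j)$. Then $\DD_0$ is the category of $\Lambda/I$-modules, and $\DD_r$ contains all modules. To get a contradiction, we show that if $\DD_{j-1}$ has finitely many indecomposables, then so does $\DD_j$.

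Put $X=X_{h_j}$, $\bar X=X/XI$ and $D=\End(h_j)$. For $N\in\DD_{j-1}$, let $M(N)$ consist of the classes in $\Ext^1(N,X)$ which vanish in $\Ext^1(N,\bar X)$, and whose pullbacks along all maps to $N$ from $\Lambda/I$ and from the $X_{h_i}$ vanish. These classes come from $\Ext^1(N,XI)$. So $\End(X)$ acts on $M(N)$ through $D$, and $M$ defines a problem with one vertex on $\DD_{j-1}^{\rm op}$. For $\eta\in M(N)^a$, let
$$0\longrightarrow X^a\overset{\iota}\longrightarrow Y_\eta\longrightarrow N\longrightarrow0$$
be the corresponding extension. Exactness under $\Hom(\Lambda/I,-)$ gives exactness on the spaces $W$, and a lift of $X_{h(N)}\to N$ gives a splitting. Thus $h(Y_\eta)=h_j^a\oplus h(N)$.

\smallskip
\emph{The problem is discrete.} Let $\eta,\eta'\in M(N)^a$, and let $\varphi:Y_\eta\to Y_{\eta'}$ be an isomorphism. As $\Hom(h_j,h(N))=0$, it induces an automorphism $\gamma\in\mathrm{GL}_a(D)$ of $h_j^a$. Lift this to $\tilde\gamma\in\End(X^a)$. The map $\varphi\iota-\iota'\tilde\gamma$ factors through $X^a\to\bar X^a$, and hence through $\iota$.

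After correcting $\varphi$, we get a morphism of extensions, so $\gamma\eta=\nu^*\eta'$ for some $\nu\in\End(N)$. Symmetrically, $\gamma^{-1}\eta'=\nu'^*\eta$. Therefore $\gamma\eta$ and $\eta'$ generate the same $\End(N)$-module, and they differ by an automorphism of $N$. Since there are only finitely many modules $Y_\eta$ for given $N$ and $a$, discreteness follows.

\smallskip
By Corollary~\ref{c:subspace}, the modules $Y_\eta$ have only finitely many indecomposable summands altogether. It remains to see that each $Y\in\DD_j$ is a summand of some $Y_\eta$. Write $h(Y)=h_j^a\oplus h'$ with $h'\in\operatorname{add}(h_1\oplus\dots\oplus h_{j-1})$. Lift the first inclusion to $X^a\to Y$. It embeds $X^aI$; let $N$ be the quotient of $Y$ by this submodule. Then $h(N)=h'$, and we have an exact sequence
$$0\longrightarrow X^a\longrightarrow Y\oplus\bar X^a\longrightarrow N\longrightarrow0.$$
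Its class vanishes in $\Ext^1(N,\bar X^a)$. The functor $h$ takes it to a split exact sequence, so it is exact under $\Hom(\Lambda/I,-)$. A map $X_{h_i}\to N$ lifts modulo a map factoring through the projective $\Lambda/I$-module $X_{h_i}/X_{h_i}I$, and hence it lifts. So the class belongs to $M(N)^a$.
\end{proof}

\section{The main theorem}

We begin with the observation which allows us to shrink the ground ring. No separability is assumed.

\begin{lem}\label{l:merge} Let $R_0\subseteq R$ be Cohen rings, $\Lambda_0$ a finite $R_0$-algebra, $\Lambda=\Lambda_0\otimes R$, and $\mathcal C$ a component of $\Gamma_\Lambda$. Only finitely many regular components of $\Gamma_{\Lambda_0}$ contain a module $X$ such that $X\otimes R$ has a direct summand in $\mathcal C$.\end{lem}

\begin{proof} The extension preserves minimal projective presentations. It also commutes with the standard duality, since Cohen rings are self-injective. So it commutes with $\tau$ and $\tau^{-1}$. In particular, if $X$ is stable, then all indecomposable summands of $X\otimes R$ are stable.

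The stable modules of $\mathcal C$ form a subquiver with finitely many connected pieces. Indeed, if $\mathcal C$ is not regular, then each piece contains a neighbour of a non-stable module. After a shift by a power of $\tau$, it contains a neighbour of a projective or injective module, and there are finitely many of those.

Let $X,Y$ lie in different regular components of $\Gamma_{\Lambda_0}$. Suppose that summands $X'$ of $X\otimes R$ and $Y'$ of $Y\otimes R$ lie in the same piece. A shortest path between their $\tau$-orbits lifts to a sectional path, possibly of length zero, from some $\tau^iX'$ to $Y'$. By Theorem~\ref{t:known}(1), $\Hom(\tau^iX',Y')\neq\rad^n(\tau^iX',Y')$ for some $n$.

On the other hand, $\Hom(\tau^iX,Y)=\rad^n(\tau^iX,Y)$. This equality survives the extension to $R$ and passes to direct summands, a contradiction. So each piece accounts for at most one regular component of $\Gamma_{\Lambda_0}$.
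\end{proof}

Next comes the invariant. For an indecomposable module $X$ over a finite algebra over a Cohen ring, let $e(X)$ be the dimension of $\End(X)/\rad\End(X)$ over the residue field.

\begin{lem}\label{l:primes} There is a constant $c$, depending only on the algebra, such that the set of primes $\ell>c$ dividing $e(X)$ depends only on the component of $X$.\end{lem}

\begin{proof} There is $c_1$ such that the other terms of the sink map and the source map of any indecomposable $X$ have length at most $c_1|X|$. Let $X\to Y$ be an arrow. Let $a$ be the multiplicity of $X$ in the sink map of $Y$, and $b$ that of $Y$ in the source map of $X$. Then $a|X|\le c_1|Y|$ and $b|Y|\le c_1|X|$, so $ab\le c_1^2$. Both $a\,e(X)$ and $b\,e(Y)$ equal the dimension of $\rad(X,Y)/\rad^2(X,Y)$. Take $c=c_1^2$.
\end{proof}

To make large primes appear, we arrange the modules from Theorem~\ref{t:family} along a curve.

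\begin{lem}\label{l:curve} Let $\Lambda$ and $k$ be as in Theorem~\ref{t:family}, with $\Lambda$ of infinite type. There are a module $N$, a semisimple module $V$, a smooth irreducible locally closed curve $Z$ in the $k$-space $\Ext^1(N,V)$, and a number $B$ with the following property. The middle terms $Y_z$, $z\in Z(k)$, are indecomposable, and each isomorphism class occurs at most $B$ times.\end{lem}

\begin{proof} Let $d$ be the least length in which there are infinitely many modules. Only finitely many of them are decomposable. Replace $\Lambda$ by a factor ring which has infinitely many modules of length $d$ and is minimal with this property. Let $I$ be a minimal ideal inside its radical. There are $N$ and a semisimple $V$ such that infinitely many modules $Y$ of length $d$ satisfy $Y/YI\cong N$ and $YI\cong V$.

The classes $z\in\Ext^1(N,V)$ with $Y_zI=V$ form an open set $O$. The group $\Aut(N)\times\Aut(V)$ acts on it through the unit group $H$ of a finite-dimensional $k$-algebra. Two points of $O(k)$ have isomorphic middle terms exactly when they are in one $H(k)$-orbit. This is the same as being in one geometric orbit, since the equation $\alpha_*z=\beta^*z'$ is linear in $(\alpha,\beta)$ and $k$ is infinite.

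Let $Z_0$ be a minimal closed subset of $O$ whose $k$-points meet infinitely many orbits. It is irreducible and its $k$-points are dense, so it is generically smooth. By minimality, no orbit meets it in a dense subset. Choose a smooth point $z\in Z_0(k)$ in the open subset of $Z_0$ where the dimension of the orbits is maximal. Inside this subset, take a smooth irreducible curve $Z$ through $z$ which is not contained in the closure of $Hz$.

An orbit containing a dense subset of $Z$ would have $z$ in its closure and the same dimension as $Hz$. It would thus equal $Hz$, which is impossible. So every orbit meets $Z$ in a finite set. The sizes of these sets are bounded, since the orbit relation is constructible. Finally, remove the finitely many points with decomposable middle term.
\end{proof}

We are ready for the main result.

\begin{thm}\label{t:main} Let $\Lambda$ be an Artin algebra of infinite representation type. Then $\Gamma_\Lambda$ has infinitely many components.

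More precisely, let $I$ be any ideal such that $\Lambda/I$ is of infinite type. Then there is $d$ such that the indecomposable $\Lambda/I$-modules of endolength at most $d$ meet infinitely many regular components of $\Gamma_\Lambda$.
\end{thm}

\begin{proof} We may assume that $\Lambda$ is connected, and hence finite over a Cohen ring $R$. The algebra $(\Lambda/I)\otimes R^s$ is of infinite type. Let $N,V,Z,B$ be given for it by Lemma~\ref{l:curve}. After shrinking $Z$, there is an \'etale map $t:Z\to\mathbb A^1$.

All these data involve finitely many coefficients. By Lemma~\ref{l:cohen}, there is a Cohen ring $R_0\subseteq R$ with finitely generated residue field $k_0$ such that $\Lambda=\Lambda_0\otimes R$ and $I=I_0\otimes R$, and such that $N,V,Z,t$ are defined over a finite \'etale extension $R_1\subseteq R^s$ of $R_0$. We may assume that the residue field $k_1$ of $R_1$ is Galois over $k_0$. Let $k_0^s$ be the separable closure. The Galois groups $G_1\trianglelefteq G$ of $k_0^s$ over $k_1$ and $k_0$ act on $R_0^s$, and so on the $\Lambda_0\otimes R_0^s$-modules.

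A finitely generated field is finite or has a discrete valuation. So $k_1$ has a separable extension of degree $\ell$ for each prime $\ell$ other than its characteristic. As the image of $t$ is cofinite, for all large primes $\ell>B$ there is $z\in Z(k_0^s)$ such that $t(z)$ has degree $\ell$ over $k_1$.

The $G_1$-orbit of $z$ has size divisible by $\ell$. It maps onto the orbit of the indecomposable $\Lambda_0\otimes R_0^s$-module $Y_z$, and the fibres have a common size at most $B$. Hence $\ell$ divides the size of the $G_1$-orbit of $Y_z$, and also that of its $G$-orbit.

Let $R_z$ be the \'etale extension of $R_1$ with residue field $k_1(z)$, and let $Y$ be the middle term of $z$ over $R_z$. As a $\Lambda_0$-module, $Y$ has an indecomposable summand $X_\ell$ such that $Y_z$ is a summand of $X_\ell\otimes R_0^s$. The isomorphism classes of indecomposable summands of $X_\ell\otimes R_0^s$ correspond to the simple quotients of $(\End(X_\ell)/\rad)\otimes k_0^s$. They form one $G$-orbit, whose size is the separable degree of the centre of $\End(X_\ell)/\rad$ over $k_0$. It follows that
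$$\ell\ \text{ divides }\ e(X_\ell).$$

By Lemma~\ref{l:primes}, the modules $X_\ell$ meet infinitely many components of $\Gamma_{\Lambda_0}$, almost all of them regular. By Lemma~\ref{l:merge}, the indecomposable summands of the modules $X_\ell\otimes R$ meet infinitely many components of $\Gamma_\Lambda$, again almost all regular.

These summands are annihilated by $I$. Each of them is a summand of $Y\otimes_{R_z}R'$ for a local factor $R'$ of $R_z\otimes_{R_0}R$. The length $d$ of this module over $R'$ does not depend on $z$, and it bounds the endolength.
\end{proof}

The exact number of components follows at once.

\begin{cor} Let $\Lambda$ be a connected Artin algebra of cardinality $\kappa$. Then $\Gamma_\Lambda$ has one component if $\Lambda$ is of finite representation type, and exactly $\kappa+\aleph_0$ components otherwise.\end{cor}

\begin{proof} The first case is classical \cite{ARS}. In the second case, there are at most $\kappa+\aleph_0$ modules, so Theorem~\ref{t:main} gives the result for countable $\kappa$. Let $\kappa$ be uncountable. It is then the cardinality of the residue field of $R$, and Lemma~\ref{l:curve} gives $\kappa$ indecomposable $\Lambda\otimes R^s$-modules. Each is a summand of $X\otimes R^s$ for an indecomposable $\Lambda$-module $X$, so there are $\kappa$ such modules $X$. It remains to recall that every component is countable.
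\end{proof}

\end{document}
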